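\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=black]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\ud}{\overline{\mathbf{d}}}
\newcommand{\ld}{\underline{\mathbf{d}}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\spt}{\operatorname{spt}}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{claim}[equation]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
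\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\title[Projections and Slices of Scaling Measures]{Absolutely Continuous Projections and Slices of Scaling Measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi_\lambda$, $\lambda\in\R^N$, be a family of $\R^m$-valued generalised projections in the sense of Peres and Schlag, and let $\mu$ be a measure of dimension $s>m$. For which $\lambda$ is the image of $\mu$ absolutely continuous, with slices of dimension $s-m$? For general measures, the sharp bound for the dimension of the exceptional parameters is $N+m-s$. We prove that this bound can be replaced by its integer part whenever $\mu$ is a scaling measure whose sceneries have dimension $s$, and that the new bound is sharp. In particular, for a real-valued family with one parameter the exceptional set has dimension zero. The result applies to all self-similar and self-conformal measures, without separation conditions, and to products of ergodic $\times p$-invariant measures. The proof uses neither a convolution structure nor additive combinatorics.
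\end{abstract}

\maketitle

\section{Introduction}

A family of maps $\pi_\lambda\colon\Omega\to\R^m$, indexed by an open subset of $\R^N$, is called a family of \emph{generalised projections} if it depends smoothly on $\lambda$, and if two points with nearly the same image can be pulled apart at a definite speed by moving $\lambda$. The notion is due to Peres and Schlag \cite{PS}; see Definition \ref{projections}. It covers the orthogonal projections from $\R^n$ to $m$-planes, for which $N=m(n-m)$, the maps $(x,y)\mapsto x-\lambda y$, and the maps $x\mapsto|x-\lambda|^2$.

We first recall what is known for general sets. Let $B$ be a Borel set with $\mathcal{H}^s(B)>0$, where $s>m$. By the theorems of Marstrand \cite{Mar} and Mattila (see \cite{Mat}), almost every orthogonal projection of $B$ to an $m$-plane has positive measure, and positively many fibres meet $B$ in dimension at least $s-m$. Falconer \cite{Fa}, and Peres and Schlag \cite{PS} for generalised projections, proved that
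\begin{equation}\label{falconer}
\dim\{\lambda:\calL^m(\pi_\lambda(B))=0\}\le N+m-s.
\end{equation}
The slicing theorem was extended to generalised projections by J\"arvenp\"a\"a, J\"arvenp\"a\"a and Niemel\"a \cite{JJN}. Orponen \cite{Or1} then showed, for $N=m=1$, that
\begin{equation}\label{slicing}
\calL^m(\{z:\dim[B\cap\pi_\lambda^{-1}\{z\}]\ge s-m\})>0
\end{equation}
outside a set of parameters of dimension at most $2-s$. For versions in higher dimensions see \cite[Chapter 6]{Mat} and \cite{Bu}. These bounds are sharp, by examples going back to Kaufman and Mattila \cite{KM}.

The sharp examples resemble a lattice along a sparse sequence of scales, and look quite different in between. The fractals that arise in dynamics have the same statistics at all scales, and for them one expects far fewer exceptions. The general notion is that of a \emph{scaling measure}: the blow-ups of the measure around a typical point equidistribute. It was developed by Furstenberg \cite{Fu2}, Gavish \cite{Ga} and Hochman \cite{Ho1}.

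For the \emph{dimension} of projections this expectation has been confirmed in considerable generality. Hochman and Shmerkin \cite{HS} introduced the method of local entropy averages for this purpose. Wu \cite{Wu2} proved that an ergodic CP-distribution in the plane has only countably many exceptional directions, and Orponen \cite{Or2} obtained a discretised projection theorem for planar Ahlfors regular sets which applies to any set of directions of positive dimension. However, a projection of full dimension may be singular, so these results give neither positive measure nor \eqref{slicing}.

\emph{Absolute continuity} has been accessible only with more structure. Shmerkin and Solomyak \cite{SS} proved that a planar homogeneous self-similar measure of dimension greater than one, with strong separation, has absolutely continuous projections outside a zero-dimensional set of directions. They write the measure as a convolution, and apply Hochman's theorem \cite{Ho3} to one factor and a Fourier decay estimate to the other. More recently, Algom, Rodriguez Hertz and Wang \cite{ARW1,ARW2} and Jin and Sahlsten \cite{JS1,JS2} have obtained absolute continuity of prescribed projections, or of all of them, for classes of self-similar and self-conformal measures with suitable rotations or non-linearity. For those classes their conclusions are stronger than ours. We are not aware of any earlier improvement of \eqref{falconer} or \eqref{slicing} for general scaling measures, or even for products of arbitrary $\times p$-invariant sets.

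This paper determines the sharp bound for scaling measures, in all dimensions. We prove that the projection is absolutely continuous, and the slices have the expected dimension, outside a set of parameters of dimension at most
\[
N+m-\lceil s\rceil .
\]
This is the integer part of the bound in \eqref{falconer}, and it is attained by simple product measures. When $N=m=1$, the number $2-s$ of \cite{Fa,PS,Or1} is replaced by zero. The precise statement is Theorem \ref{main}, and applications are given in Sections \ref{sharpness} and \ref{further}.

Here is the idea of the proof. We estimate the part of $\pi_{\lambda\sharp}\mu$ at frequency about $2^M$ by adding up the contributions of dyadic cubes, from small cubes to large ones. Consider a cube of side $2^{-l}$. Moving $\lambda$ by about $2^{l-M}$ hardly changes the contribution of any one of its small subcubes, but it changes their relative phases. So either few subcubes overlap in the projection, or their contributions cancel for most $\lambda$. In an $L^p$ norm with $p$ very close to $1$, both alternatives give a gain of the same order. The resulting estimate improves any lower bound for the local dimension of the projections by a fixed amount, and can be iterated until it gives absolute continuity.

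Several ingredients have well-known ancestors. The passage from local to global information is in the spirit of \cite{HS}, and of the submultiplicativity of $L^q$ norms in \cite{NPS,Sh}. Extracting cancellation at many scales, while carrying a derivative bound through the induction, is Dolgopyat's method \cite{Do}. The count of exceptional parameters is of Erd\H{o}s--Kahane type, see \cite{PSS}. Differences between consecutive smoothings of a projection are also the basic object in \cite{JS1}.

\section{Definitions and the Main Result}

Balls in $\R^n$ are closed, and may be taken with respect to either the Euclidean or the maximum norm. We write $\dim$ for Hausdorff dimension.

\begin{definition}[The Projections $\pi_\lambda$]\label{projections}
Let $\Omega\subset\R^n$ be compact, and let $\Lambda\subset\R^N$ be open. Given maps $\pi_\lambda\colon\Omega\to\R^m$, $\lambda\in\Lambda$, put
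\[
\Phi_\lambda(x,y):=\frac{\pi_\lambda(x)-\pi_\lambda(y)}{|x-y|},\qquad x\ne y.
\]
We assume the following.
\begin{itemize}
\item[(i)] The map $(\lambda,x)\mapsto\pi_\lambda(x)$ is continuous and is $C^2$ in $\lambda$. Each $\pi_\lambda$ extends to a $C^1$ map on a neighbourhood of $\Omega$.
\item[(ii)] For every compact set of parameters there is $C_0\ge1$ such that, for all $\lambda$ in that set and all $x\neq y$,
\begin{equation}\label{regularity}
|\partial_\lambda^\alpha\Phi_\lambda(x,y)|\le C_0,\qquad|\alpha|\le2,
\end{equation}
and, for every unit vector $e\in\R^m$,
\begin{equation}\label{transversality}
|\Phi_\lambda(x,y)|+|\nabla_\lambda(e\cdot\Phi_\lambda(x,y))|\ge C_0^{-1}.
\end{equation}
\end{itemize}
\end{definition}

Conditions \eqref{regularity} and \eqref{transversality} are regularity and transversality of order zero in the sense of \cite{PS}.

Let $\ud$ and $\ld$ denote the upper and lower density of a subset of $[0,\infty)$ or of $\N$. The \emph{scenery} of a measure $\mu$ at $x\in\spt\mu$ is the family of probability measures
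\[
\mu_{x,t}(A):=\frac{\mu(x+2^{-t}A)}{\mu(B(x,2^{-t}))},\qquad A\subset B(0,1),\ t\ge0.
\]

\begin{definition}[Scaling Measures]\label{scaling}
A compactly supported probability measure $\mu$ on $\R^n$ is \emph{$s$-scaling} if the following hold for $\mu$ almost every $x$.
\begin{itemize}
\item[(S1)] The averages $T^{-1}\int_0^T\delta_{\mu_{x,t}}\,dt$ converge weakly, as $T\to\infty$, to some distribution $P_x$ on the space of probability measures on $B(0,1)$.
\item[(S2)] For every $\varepsilon>0$,
\[
\lim_{k\to\infty}\ud\{t:\mu_{x,t}(B(0,2^{-k}))>2^{-(s-\varepsilon)k}\}=0.
\]
\end{itemize}
\end{definition}

Condition (S1) is the usual definition of a scaling measure. Condition (S2) says that the sceneries have dimension at least $s$. It is automatic for Ahlfors $s$-regular measures. By the portmanteau theorem, it also holds if $P_x$ almost every measure has lower local dimension at least $s$ at the origin.

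We can now state the main theorem. Let $\mu_{\lambda,z}$ be the conditional measures of $\mu$ on the fibres $\pi_\lambda^{-1}\{z\}$.

\begin{thm}\label{main}
Let $(\pi_\lambda)_{\lambda\in\Lambda}$ be as in Definition \ref{projections}, and let $\mu$ be an $s$-scaling measure on $\Omega$ with $s>m$. Then there is a Borel set $E\subset\Lambda$ with
\[
\dim E\le N+m-\lceil s\rceil
\]
such that the following hold for all $\lambda\in\Lambda\setminus E$.
\begin{itemize}
\item[(a)] $\pi_{\lambda\sharp}\mu\ll\calL^m$.
\item[(b)] For $\pi_{\lambda\sharp}\mu$ almost every $z$ and $\mu_{\lambda,z}$ almost every $x$, the lower and upper local dimensions of $\mu_{\lambda,z}$ at $x$ are those of $\mu$ at $x$, minus $m$.
\end{itemize}
In particular, \eqref{slicing} holds for all $\lambda\in\Lambda\setminus E$ and all Borel sets $B$ with $\mu(B)>0$.
\end{thm}

\begin{remark}\label{dimension}
Integrating $\log(1/\mu_{x,t}(B(0,2^{-k})))$ over $t\in[0,T]$ shows that (S2) forces the lower local dimension of $\mu$ to be at least $s$ almost everywhere. So the last assertion of the theorem follows from (a) and (b). It also follows that $s\le n$. Moreover $s\le N+m$, since the map $x\mapsto(\pi_\lambda(x),\nabla_\lambda(e\cdot\pi_\lambda(x)))$ is bi-Lipschitz by \eqref{regularity} and \eqref{transversality}.
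\end{remark}

The following known results supply examples. They are not used in the proof of Theorem \ref{main}.

\begin{thm}\label{examples}
\emph{(i) (Hochman \cite{Ho1})} Suppose that (S1) holds, and that $P_x$ is almost everywhere equal to one ergodic fractal distribution $P$. Then $\mu$ is exact dimensional, and $P$ almost every measure has local dimension $\dim\mu$ at the origin. Hence $\mu$ is $s$-scaling with $s=\dim\mu$.

\emph{(ii)} The hypothesis of \emph{(i)} holds for every self-conformal measure on $\R^n$, with no separation condition \emph{(B\'ar\'any, K\"aenm\"aki, Py\"or\"al\"a and Wu \cite{BKPW})}. It also holds for every measure on $[0,1)$ which is invariant and ergodic under $x\mapsto px\bmod1$ \emph{(Hochman \cite{Ho2})}.
\end{thm}

\section{Preliminary Lemmas}

We fix $\mu$ and $s$ as in Theorem \ref{main}, replace $\Omega$ by $\spt\mu$, and write
\[
q:=\lceil s\rceil-m\in\{1,\dots,N\}.
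\]
We also fix a probability measure $\nu$ on the parameters and a number $\gamma\in(0,1)$ such that
\begin{equation}\label{gamma}
s-m\ge q-1+\gamma\qquad\text{and}\qquad\nu(B(\lambda,r))\le C_\nu r^{N-q+\gamma}.
\end{equation}
Our task is to prove (a) and (b) for $\nu$ almost every $\lambda$. After localising and rescaling the parameters, we may assume that $\nu$ is carried by $[0,1)^N$ and that $[0,1]^N\subset\Lambda$.

Throughout, $K$ is a large integer, and
\begin{equation}\label{constants}
c:=\frac{\gamma^3}{360N^2},\qquad k:=\Big\lfloor\frac{\gamma K}{8N}\Big\rfloor,\qquad\beta:=2^{-3K},\qquad p:=1+\beta.
\end{equation}
The letter $C$ and the notation $\lesssim$ refer to constants that may depend on the data fixed above, but \textbf{not on $K$}. We write $\lesssim_K$ when dependence on $K$ is allowed.

Let $\calD_l$ be the family of half-open dyadic cubes in $\R^n$ with side $2^{-l}$ and positive $\mu$ measure, and let $Q_l(x)\in\calD_l$ be the cube containing $x$. In every $Q\in\calD_l$ we choose a point $x_Q\in\Omega$. The \emph{children} of $Q$ are the cubes of $\calD_{l+K}$ inside $Q$. The concentric cube with three times the side is $3Q$; it contains $B(x,2^{-l})$ for all $x\in Q$.

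We measure the local behaviour of the projections by the mass of the tubes
\[
T_\lambda(x;r,r'):=\{y\in\Omega\cap B(x,r):|\pi_\lambda(y)-\pi_\lambda(x)|\le r'\}.
\]
For $R\in\N$, put
\[
\rho_R(\lambda,x,t):=\frac{\mu(T_\lambda(x;2^{-t},2^{-t-R}))}{\mu(B(x,2^{-t}))}.
\]

\begin{definition}
Let $0\le u\le m$. We say that $H(u)$ holds if, for every $v<u$,
\[
\lim_{R\to\infty}\iint\ud\{t:\rho_R(\lambda,x,t)>2^{-vR}\}\,d\mu(x)\,d\nu(\lambda)=0.
\]
\end{definition}

The statement $H(0)$ is trivially true. We will prove $H(m)$ in finitely many steps, and then deduce the theorem. The first lemma is the only place where (S1) is used.

\begin{lemma}\label{densities}
For $\mu$ almost every $x$, and for all $\lambda$, $R$ and $\theta>0$,
\[
\ud\{t:\rho_{R+2}(\lambda,x,t)>2\theta\}\le\ld\{t:\rho_R(\lambda,x,t)>\theta\}.
\]
\end{lemma}

\begin{proof}
Let $L$ be the derivative of $\pi_\lambda$ at $x$. Define $X:=\{y:|Ly|\le2^{-R-1}\}$ and $X':=\{y:|Ly|<3\cdot2^{-R-2}\}$. For all large $t$, differentiability gives
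\[
\rho_{R+2}(\lambda,x,t)\le\mu_{x,t}(X)\qquad\text{and}\qquad\mu_{x,t}(X')\le\rho_R(\lambda,x,t).
\]
The set of measures $\{\sigma:\sigma(X)\ge2\theta\}$ is closed, and it is contained in the open set $\{\sigma:\sigma(X')>\theta\}$. By the portmanteau theorem, the upper density in the lemma is at most the $P_x$ measure of the first set, and the lower density is at least the $P_x$ measure of the second.
\end{proof}

Next we single out the scales at which $H(u)$ is visible. The integer $a$ below is a constant, independent of $K$, which will be specified after Lemma \ref{weights}.

\begin{definition}[Good Levels]\label{good}
Fix $u\in[0,m]$. A level $l\in\N$ is \emph{good for $(\lambda,x)$} if, for both $j=0$ and $j=k$,
\begin{equation}\label{goodIneq}
\mu(T_\lambda(x;2^{a-l-j},2^{a-l-K}))\le2^{-sj-u(K-j)+cK/2}\mu(B(x,2^{-l})).
\end{equation}
Otherwise it is \emph{bad}.
\end{definition}

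\begin{lemma}\label{fewBad}
If $H(u)$ holds, then
\[
\eta_K:=\iint\ud\{l\in\N:l\text{ is bad for }(\lambda,x)\}\,d\mu(x)\,d\nu(\lambda)\to0\qquad\text{as }K\to\infty.
\]
\end{lemma}

\begin{proof}
Write $\varepsilon=c/4$ and $m_t=\mu(B(x,2^{-t}))$. Suppose that $m_{l-a-1}\le2^{\varepsilon K}m_l$, and that some $t\in[l-a-1,l-a]$ satisfies
\begin{gather*}
\rho_K(\lambda,x,t)\le2^{-(u-\varepsilon)K},\qquad\rho_{K-k}(\lambda,x,t+k)\le2^{-(u-\varepsilon)(K-k)},\\
m_{t+k}\le2^{-(s-\varepsilon)k}m_t.
\end{gather*}
The tube in \eqref{goodIneq} is contained in $T_\lambda(x;2^{-t-j},2^{-t-K})$, so $l$ is good.

Consider the set of $t$ violating one of the three displayed conditions. The integral of its upper density tends to zero with $K$, by $H(u)$, (S2) and dominated convergence. As for the remaining condition, the upper local dimension of $\mu$ is at most $n$ almost everywhere, so
\[
\sum_{l\le T}\log_2\frac{m_{l-a-1}}{m_l}\le(a+1)\log_2\frac1{m_T}\le(a+1)(n+o(1))T.
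\]
Hence the levels with $m_{l-a-1}>2^{\varepsilon K}m_l$ have upper density at most $(a+1)n/(\varepsilon K)$.
\end{proof}

Let $U\subset[0,1)^N$ be a dyadic cube of side $2^{-2K}$. A cube $Q'\in\calD_{l+K}$ is \emph{$U$-good} if $l$ is good for at least one pair $(\lambda,x)\in U\times(Q'\cap\Omega)$. Put
\[
\bb_U(x;l,M):=\#\{j\in\N:l\le j<M\text{ and }Q_{j+K}(x)\text{ is not $U$-good}\}.
\]
For every $\lambda\in U$, this is at most the number of levels in $[l,M)$ which are bad for $(\lambda,x)$. To a child $Q'$ of $Q$ we attach the \emph{weight}
\begin{equation}\label{weightDef}
w(Q'):=\frac{\mu(3Q')}{\mu(3Q)}\cdot\begin{cases}2^{(u-c/2)K},&\text{if $Q'$ is $U$-good},\\2^{-nK},&\text{otherwise}.\end{cases}
\end{equation}
The weight of a family of children is the sum of their weights. Since the cubes $3Q'\subset3Q$ have overlap at most $3^n$, the family of all children has weight at most $3^n2^{mK}$. Inside a single tube, the weights behave like a measure of dimension $s-u$:

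\begin{lemma}\label{weights}
Let $A\ge1$. If $a$ is large enough in terms of $A$, $C_0$ and the dimensions, the following holds. Let $Q\in\calD_l$, $\lambda\in U$ and $j\in\{0,k\}$. Let $\calF$ be a family of children of $Q$ such that, for all $Q',Q''\in\calF$,
\[
|x_{Q'}-x_{Q''}|\le A2^{-l-j}\qquad\text{and}\qquad|\pi_\lambda(x_{Q'})-\pi_\lambda(x_{Q''})|\le A2^{-l-K}.
\]
Then $w(\calF)\le2\cdot3^n2^{-(s-u)j}$.
\end{lemma}

\begin{proof}
The children which are not $U$-good have total weight at most $3^n2^{-nK}\le3^n2^{-(s-u)j}$. Suppose that $\calF$ contains a $U$-good child, and let $(\lambda_1,x)$ be a pair witnessing this. If $y\in\Omega\cap3Q''$ for some $Q''\in\calF$, then $|y-x|\lesssim A2^{-l-j}$. Moreover, by \eqref{regularity},
\[
|\pi_{\lambda_1}(y)-\pi_{\lambda_1}(x)|\le|\pi_\lambda(y)-\pi_\lambda(x)|+C|\lambda-\lambda_1||y-x|\lesssim A2^{-l-K}.
\]
For large $a$, all such points $y$ lie in $T_{\lambda_1}(x;2^{a-l-j},2^{a-l-K})$. By \eqref{goodIneq} and the inclusion $B(x,2^{-l})\subset3Q$, the $U$-good members of $\calF$ have total weight at most
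\[
3^n\,2^{(u-c/2)K}\,2^{-sj-u(K-j)+cK/2}=3^n2^{-(s-u)j}.\qedhere
\]
\end{proof}

The lemma will be applied with a value of $A$ that depends only on $C_0$ and the dimensions. We fix $a$ accordingly.

\section{The Main Lemma}

Let $\phi$ be a Schwartz function on $\R^m$ whose Fourier transform equals $1$ on $B(0,1)$ and vanishes outside $B(0,2)$. Put
\[
\phi_j(z):=2^{mj}\phi(2^jz),\qquad\Delta_M:=\phi_{M+K+1}-\phi_{M+K}.
\]

\begin{lemma}\label{mainLemma}
Let $u\in[0,m]$, let $K$ be sufficiently large, and let $U$ be as above. Let $Q\in\calD_l$, $M\ge l$ and $b\ge0$. Let $F\subset Q$ be a Borel set on which $\bb_U(x;l,M)\le b$. Then
\[
\int_U\|\Delta_M*\pi_{\lambda\sharp}(\mu|_F)\|_p^p\,d\nu(\lambda)\lesssim_K\mu(Q)\Big[2^{ml}\mu(3Q)\,2^{(m-u-c)(M-l)+2nb}\Big]^\beta.
\]
\end{lemma}

The point is the term $-c$ in the exponent, which does not depend on $K$ or $u$. Young's inequality gives the same bound for the low frequencies:
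\begin{equation}\label{lowFreq}
\|\phi_{l+K}*\pi_{\lambda\sharp}(\mu|_F)\|_p^p\lesssim_K\mu(Q)[2^{ml}\mu(3Q)]^\beta.
\end{equation}
It also proves the lemma when $M<l+K$. The rest of the section deals with the case $M\geq l+K$.

\subsection{The Energies}

Let $\chi$ be a Schwartz function such that $\hat\chi$ is supported in $[-1,1]^m$ and the integer translates of $\hat\chi$ sum to $1$. Fix $M$, a measure $\mu'\le\mu$, and a vector $\xi\in\R^m$ with
\begin{equation}\label{xi}
2^{K-1}\le|\xi|\le2^{K+3}.
\end{equation}
For $Q\in\calD_l$, $l\le M$, write $\Pi^Q_\lambda(x):=2^M(\pi_\lambda(x)-\pi_\lambda(x_Q))$ and
\[
G_Q(\lambda,y):=\int_Qe^{\ii\xi\cdot\Pi^Q_\lambda(x)}\chi(y-\Pi_\lambda^Q(x))\,d\mu'(x),\qquad y\in\R^m.
\]
Up to rescaling and modulation, this is the part of $\pi_{\lambda\sharp}(\mu'|_Q)$ with frequencies near $-2^M\xi$.

To control the tails of $\chi$, we use the weighted norms
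\[
\|h\|_{(l)}^p:=\int|h|^pW_l\,dy,\qquad W_l(y):=\max\Big\{1,\frac{|y|}{A_02^{M-l}}\Big\},
\]
where $A_0:=2nC_0$. Note that $W_l(y+v)\le(1+|v|)W_l(y)$. The function $h=G_Q(\lambda,\cdot)$ has its spectrum in $[-1,1]^m$, so it is reproduced by convolution with a fixed Schwartz function. This gives the Bernstein inequalities
\begin{equation}\label{bernstein}
\|\nabla h\|_{(l)}\lesssim\|h\|_{(l)}\qquad\text{and}\qquad\|h(\cdot+v)-h\|_{(l)}\lesssim|v|\,\|h\|_{(l)},\quad|v|\le1.
\end{equation}

A \emph{parameter cube of level $l$} is a dyadic cube $I\subset U$ of side $2^{l-M-2K}$. Thus large cubes in $\Omega$ are paired with small parameter cubes. For $Q\in\calD_l$ and such a cube $I$, define the \emph{energy}
\[
\calE(Q,I):=\sup_{\lambda\in I}\,\max\Big\{\|G_Q(\lambda,\cdot)\|_{(l)},\ \max_{1\le r\le N}\frac{\|\partial_{\lambda_r}G_Q(\lambda,\cdot)\|_{(l)}}{A_12^{M-l+K}}\Big\}^p.
\]
Here $A_1$ is a large constant, chosen in Section \ref{derivatives}. Directly from the definition,
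\begin{equation}\label{bottom}
\calE(Q,I)\lesssim_K\mu'(Q)^p\qquad\text{if }M-K<l\le M.
\end{equation}
The inductive step is the following.

\begin{proposition}\label{step}
Let $Q\in\calD_l$ with $l+K\le M$, and let $Q_i$ be its children. Let $\hat I$ be a parameter cube of level $l+K$, and put
\[
S:=\sum_iw(Q_i)^{-\beta}\calE(Q_i,\hat I).
\]
All $2^{NK}$ parameter cubes $I\subset\hat I$ of level $l$ satisfy $\calE(Q,I)\le C^\beta S$. With at most $2^{(N-q+\gamma/3)K}$ exceptions, they satisfy
\[
\calE(Q,I)\le2^{-\beta\gamma^2K/(60N)}S.
\]
\end{proposition}

We prepare for the proof. Abbreviate $x_i:=x_{Q_i}$, $w_i:=w(Q_i)$ and $\calE_i:=\calE(Q_i,\hat I)$. Let $\lambda_0$ be the centre of $\hat I$, and put $a_i(\lambda):=\Pi_\lambda^Q(x_i)$. Then
\begin{equation}\label{recursion}
G_Q(\lambda,y)=\sum_if_i(\lambda,y),\qquad f_i(\lambda,y):=e^{\ii\xi\cdot a_i(\lambda)}G_{Q_i}(\lambda,y-a_i(\lambda)).
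\end{equation}
The side of $\hat I$ is $2^{l-M-K}$. So by \eqref{regularity}, for $\lambda\in\hat I$ and $|\alpha|\le2$,
\begin{equation}\label{aBounds}
|\partial^\alpha a_i(\lambda)|\le\tfrac12A_02^{M-l}\qquad\text{and}\qquad|a_i(\lambda)-a_i(\lambda_0)|\lesssim2^{-K}.
\end{equation}
The children \emph{near} $y\in\R^m$ are those with index in
\[
\calN(y):=\{i:|y-a_i(\lambda_0)|\le3A_02^{M-l-K}\}.
\]
Lemma \ref{weights} with $j=0$ gives
\begin{equation}\label{nearWeight}
w(\calN(y))\le C.
\end{equation}
Write $W_i^\lambda(y):=W_{l+K}(y-a_i(\lambda))$. For $\lambda\in\hat I$ we have
\begin{equation}\label{Wcompare}
W_l(y)\le W_i^\lambda(y)\text{ for all }i,\qquad W_l(y)\le\tfrac12W_i^\lambda(y)\text{ for }i\notin\calN(y).
\end{equation}
Indeed, if $W_l(y)>1$, then $|y-a_i(\lambda)|\ge|y|/2$, so $W_i^\lambda(y)\ge2^{K-1}W_l(y)$. If $W_l(y)=1$, it suffices to note that $W_i^\lambda(y)\ge2$ for $i\notin\calN(y)$.

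Because $p$ is so close to $1$, H\"older's inequality only registers the near children whose phases agree:

\begin{lemma}\label{holder}
Let $\lambda\in\hat I$, $y\in\R^m$, $z_i\in\mathbb{C}$ and $\theta_i\in[2^{-K},1]$. Suppose that $z:=\sum_iz_i\ne0$. Let $\calC$ be the set of $i\in\calN(y)$ such that $z_i\ne0$ and the angle between $z_i$ and $z$ is at most $2^{-K}$. Then
\[
|z|^pW_l(y)\le\Big(1+\sum_{i\in\calC}\frac{w_i}{\theta_i}\Big)^\beta\sum_i\Big(\frac{\theta_i}{w_i}\Big)^\beta|z_i|^pW_i^\lambda(y).
\]
\end{lemma}

\begin{proof}
Let $c_i$ be the positive part of the cosine of the angle between $z_i$ and $z$, with $c_i=0$ if $z_i=0$. Then $|z|\le\sum_ic_i|z_i|$. The exponent dual to $p$ is $p/\beta$. So for any $v_i>0$,
\[
|z|^p\le\Big(\sum_ic_i^{p/\beta}v_i\Big)^\beta\sum_iv_i^{-\beta}|z_i|^p.
\]
We take $v_i:=(w_i/\theta_i)(W_l(y)/W_i^\lambda(y))^{1/\beta}$. By \eqref{Wcompare}, $v_i\le w_i/\theta_i$ for all $i$, and $v_i\le2^{-1/\beta}w_i/\theta_i$ for $i\notin\calN(y)$. For $i\in\calN(y)\setminus\calC$ we have
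\[
c_i^{p/\beta}\le\exp(-2^{-2K}/(2\beta))=\exp(-2^{K-1}).
\]
Finally, $\sum_iw_i/\theta_i\le3^n2^{(m+1)K}$. So for large $K$, the indices outside $\calC$ contribute at most $1$ to $\sum_ic_i^{p/\beta}v_i$.
\end{proof}

Take $\theta_i=1$, use \eqref{nearWeight} and integrate in $y$. For arbitrary functions $h_i$ and $\lambda\in\hat I$, we obtain
\begin{equation}\label{noLoss}
\Big\|\sum_ie^{\ii\xi\cdot a_i(\lambda)}h_i(\cdot-a_i(\lambda))\Big\|_{(l)}^p\le C^\beta\sum_iw_i^{-\beta}\|h_i\|_{(l+K)}^p.
\end{equation}
In particular $\|G_Q(\lambda,\cdot)\|_{(l)}^p\le C^\beta S$ for all $\lambda\in\hat I$.

\subsection{The Derivatives}\label{derivatives}

Differentiating \eqref{recursion} expresses $\partial_{\lambda_r}G_Q$ as a sum of the form in \eqref{noLoss}, with
\[
h_i=\partial_{\lambda_r}G_{Q_i}+\ii(\xi\cdot\partial_{\lambda_r}a_i)G_{Q_i}-\partial_{\lambda_r}a_i\cdot\nabla_yG_{Q_i}.
\]
By \eqref{xi}, \eqref{bernstein} and \eqref{aBounds},
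\[
\frac{\|h_i\|_{(l+K)}}{A_12^{M-l+K}}\le\Big(2^{-K}+\frac C{A_1}\Big)\calE_i^{1/p},
\]
where $C$ does not depend on $A_1$. We fix $A_1:=4C$, so that the bracket is at most $1/2$. By \eqref{noLoss}, the derivative term in $\calE(Q,I)$ is then at most $C^\beta S/2$. Since $\beta K\to0$, this is smaller than both bounds in Proposition \ref{step}. The first assertion of the proposition is proved, and for the second it remains to estimate $\|G_Q(\lambda,\cdot)\|_{(l)}$.

The derivative bounds also show that, on $\hat I$, the function $f_i$ depends on $\lambda$ essentially only through its phase. Put
\[
g_i(y):=G_{Q_i}(\lambda_0,y-a_i(\lambda_0)).
\]
For $\lambda\in\hat I$, the definition of $\calE_i$ gives
\[
\|G_{Q_i}(\lambda,\cdot)-G_{Q_i}(\lambda_0,\cdot)\|_{(l+K)}\lesssim2^{l-M-K}\,2^{M-l}\,\calE_i^{1/p}=2^{-K}\calE_i^{1/p}.
\]
Together with \eqref{bernstein} and \eqref{aBounds}, this yields
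\begin{equation}\label{model}
\int|f_i(\lambda,y)-e^{\ii\xi\cdot a_i(\lambda)}g_i(y)|^p\,W_i^\lambda(y)\,dy\le(C2^{-K})^p\calE_i.
\end{equation}
For a constant $L$, let $\calB(\lambda,y)$ be the set of those $i$ for which
\[
|f_i(\lambda,y)-e^{\ii\xi\cdot a_i(\lambda)}g_i(y)|>L2^{-K}|f_i(\lambda,y)|.
\]
By \eqref{model}, we can fix $L$, independently of $K$, so that
\begin{equation}\label{errorMass}
\int_{\{y:\,i\in\calB(\lambda,y)\}}|f_i(\lambda,y)|^pW_i^\lambda(y)\,dy\le\frac{\calE_i}4\qquad\text{for all }i\text{ and }\lambda\in\hat I.
\end{equation}

\subsection{The Phases}

Let $I\subset\hat I$ be a parameter cube of level $l$, with centre $\lambda_I$. By \eqref{xi} and \eqref{aBounds},
\begin{equation}\label{phaseI}
|\xi\cdot a_i(\lambda)-\xi\cdot a_i(\lambda_I)|\le C_12^{-K},\qquad\lambda\in I,
\end{equation}
for a constant $C_1$. Put $L':=1+2L+C_1$ and $\theta:=2^{-\gamma k/2}$.

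We say that $y\in\R^m$ \emph{resonates with $I$} if there is a set $\calC\subset\calN(y)$ with $w(\calC)\ge\theta$ such that the numbers $e^{\ii\xi\cdot a_i(\lambda_I)}g_i(y)$, $i\in\calC$, are non-zero and all lie within angle $L'2^{-K}$ of a common direction.

\begin{claim}\label{count}
Every $y\in\R^m$ resonates with at most $C2^{(N-q+\gamma/4)K}$ cubes $I$.
\end{claim}

\begin{proof}
Write $\lambda=\lambda_0+2^{l-M-K}\zeta$, where $\zeta\in[-\frac12,\frac12]^N$. In this variable the cubes $I$ have side $2^{-K}$. By Taylor's formula and \eqref{aBounds},
\begin{equation}\label{taylor}
\xi\cdot a_i(\lambda)=\xi\cdot a_i(\lambda_0)+b_i\cdot\zeta+O(2^{-K}),
\end{equation}
where $b_i:=2^{l-M-K}\nabla(\xi\cdot a_i)(\lambda_0)\in\R^N$ satisfies $|b_i|\lesssim1$.

We first show that the vectors $b_i$, $i\in\calN(y)$, are well spread. For $i,i'\in\calN(y)$ we have $|\pi_{\lambda_0}(x_i)-\pi_{\lambda_0}(x_{i'})|\le6A_02^{-l-K}$. So \eqref{transversality}, with $e=\xi/|\xi|$, gives
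\[
|x_i-x_{i'}|\lesssim2^{-l-K}+2^{-l}|b_i-b_{i'}|.
\]
By Lemma \ref{weights} with $j=k$, the indices $i\in\calN(y)$ with $b_i$ in a given ball of radius $2^{-k}$ therefore have weight $\lesssim2^{-(s-u)k}$. By \eqref{gamma} and $u\le m$, this is at most $2^{-(q-1+\gamma)k}$. If $V\subset\R^N$ is an affine subspace of dimension at most $q-1$, then covering by such balls gives, for large $K$,
\begin{equation}\label{slab}
w(\{i\in\calN(y):\operatorname{dist}(b_i,V)\le2^{-k}\})\le C2^{-\gamma k}\le\theta/2.
\end{equation}

Call a tuple $(i_0,\dots,i_q)\in\calN(y)^{q+1}$ \emph{independent} if each $b_{i_j}$, $j\ge1$, is at distance more than $2^{-k}$ from the affine span of the preceding ones. Give it the weight $w_{i_0}\cdots w_{i_q}$. Suppose that $y$ resonates with $I$, with associated set $\calC_I$. Choosing the indices one at a time and using \eqref{slab}, we see that the independent tuples in $\calC_I^{q+1}$ have total weight at least $(\theta/2)^{q+1}$. On the other hand, by \eqref{nearWeight}, the total weight of all tuples is at most $C$.

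Now fix an independent tuple. If it lies in $\calC_I^{q+1}$, then by \eqref{phaseI} and \eqref{taylor} every point $\zeta$ of $I$ satisfies
\[
(b_{i_j}-b_{i_0})\cdot\zeta\in\tau_j+2\pi\Z+O(2^{-K}),\qquad1\le j\le q,
\]
where the numbers $\tau_j$ depend only on $y$ and the tuple. The left-hand sides are bounded, so only boundedly many multiples of $2\pi$ occur. The $q$ vectors $b_{i_j}-b_{i_0}$ span a parallelepiped of volume at least $2^{-qk}$. Hence these points $\zeta$ lie in a set of Lebesgue measure $\lesssim2^{-qK+qk}$, and the tuple belongs to $\calC_I^{q+1}$ for $\lesssim2^{(N-q)K+qk}$ cubes $I$.

By double counting, the number of cubes with which $y$ resonates is
\[
\lesssim2^{(N-q)K+qk}\theta^{-(q+1)}\le2^{(N-q)K+2qk}\le2^{(N-q+\gamma/4)K}.\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Proposition \ref{step}]
The function
\[
\Gamma(y):=\sum_iw_i^{-\beta}|g_i(y)|^pW_i^{\lambda_0}(y)
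\]
has integral at most $S$. Declare $I$ \emph{exceptional} if the integral of $\Gamma$ over the points that resonate with $I$ exceeds $S/32$. By Claim \ref{count}, for large $K$ there are at most $2^{(N-q+\gamma/3)K}$ exceptional cubes.

Suppose that $I$ is not exceptional, and let $\lambda\in I$. Define $\theta_i(y):=\theta$ if $y$ does not resonate with $I$ and $i\notin\calB(\lambda,y)$, and $\theta_i(y):=1$ otherwise. We apply Lemma \ref{holder} with $z_i=f_i(\lambda,y)$, and let $\calC$ be the set appearing there.

If $i\in\calC\setminus\calB(\lambda,y)$, then $g_i(y)\ne0$, and the angle between $f_i(\lambda,y)$ and $e^{\ii\xi\cdot a_i(\lambda)}g_i(y)$ is at most $2L2^{-K}$. By \eqref{phaseI}, the number $e^{\ii\xi\cdot a_i(\lambda_I)}g_i(y)$ then lies within angle $L'2^{-K}$ of $G_Q(\lambda,y)$. So if $y$ does not resonate with $I$, we have $w(\calC\setminus\calB(\lambda,y))<\theta$. Together with \eqref{nearWeight}, this shows that $\sum_{i\in\calC}w_i/\theta_i(y)\le C$ for every $y$. Hence
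\begin{equation}\label{gainIneq}
\|G_Q(\lambda,\cdot)\|_{(l)}^p\le C^\beta\sum_iw_i^{-\beta}\int\theta_i(y)^\beta|f_i(\lambda,y)|^pW_i^\lambda(y)\,dy.
\end{equation}

Without the factors $\theta_i(y)^\beta$, the sum in \eqref{gainIneq} is at most $S$. We claim that the pairs $(i,y)$ with $\theta_i(y)=1$ contribute at most $S/2$ to it. Those with $i\in\calB(\lambda,y)$ contribute at most $S/4$, by \eqref{errorMass}. For the others, $y$ resonates with $I$, and we have $|f_i(\lambda,y)|\le2|g_i(y)|$ and $W_i^\lambda\le2W_i^{\lambda_0}$. They therefore contribute at most $8\cdot S/32$.

Since $(1+e^{-x})/2\le e^{-x/3}$ for $0\le x\le1$, we conclude that
\[
\|G_Q(\lambda,\cdot)\|_{(l)}^p\le C^\beta\,\frac{1+\theta^\beta}2\,S\le C^\beta2^{-\beta\gamma k/6}S\le2^{-\beta\gamma^2K/(60N)}S
\]
for large $K$.
\end{proof}

\subsection{Completion of the Proof of Lemma \ref{mainLemma}}

Partition $F$ into Borel sets $F_0,\dots,F_{K-1}$ such that, for $x\in F_r$, at most $b/K$ of the levels counted in $\bb_U(x;l,M)$ are congruent to $l+r$ modulo $K$. Split each $F_r$ further into its intersections with the cubes of $\calD_{l+r}$. This produces $\lesssim_K1$ pieces. So it suffices to treat $\mu':=\mu|_{F_r\cap Q^0}$, where $Q^0\in\calD_{l+r}$ and $Q^0\subset Q$.

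The functions $\chi_{M,\xi}(z):=2^{mM}e^{-\ii2^M\xi\cdot z}\chi(2^Mz)$, $\xi\in\Z^m$, have Fourier transforms summing to $1$. Only those with $\xi$ as in \eqref{xi} meet the spectrum of $\Delta_M$. Since $\|\Delta_M\|_1\lesssim1$, it is enough to bound, for each such $\xi$, the $\nu$-integral of
\begin{equation}\label{rescale}
\|\chi_{M,\xi}*\pi_{\lambda\sharp}\mu'\|_p^p=2^{m\beta M}\|G_{Q^0}(\lambda,\cdot)\|_p^p.
\end{equation}

Put $l_j:=l+r+jK$, and let $J$ be the largest integer with $l_J\le M$. For $\lambda\in U$, let $I_j(\lambda)$ be the parameter cube of level $l_j$ containing $\lambda$. Every cube $Q^J\in\calD_{l_J}$ inside $Q^0$ determines a chain $Q^0\supset Q^1\supset\dots\supset Q^J$ with $Q^j\in\calD_{l_j}$. Let $Y(Q^J,\lambda)$ be the number of $j\in[0,J)$ for which $I_j(\lambda)$ is \emph{not} among the exceptions of Proposition \ref{step} for the pair $(Q^j,I_{j+1}(\lambda))$. Iterating the proposition and using \eqref{bottom}, we get
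\begin{equation}\label{iterated}
\|G_{Q^0}(\lambda,\cdot)\|_p^p\lesssim_KC^{\beta J}\sum_{Q^J}\mu'(Q^J)^p\,2^{-\beta\gamma^2KY(Q^J,\lambda)/(60N)}\prod_{j=1}^Jw(Q^j)^{-\beta}.
\end{equation}

If $\mu'(Q^J)>0$, then $Q^J$ meets $F_r$, so at most $b/K$ of the cubes $Q^1,\dots,Q^J$ fail to be $U$-good. The product of the weights \eqref{weightDef} telescopes, and
\begin{equation}\label{telescope}
\prod_{j=1}^Jw(Q^j)\ge\frac{\mu'(Q^J)}{\mu(3Q)}\,2^{(u-c/2)KJ-2nb}.
\end{equation}

Next fix $Q^J$, and count the cubes $I_0(\lambda)$ for which $Y(Q^J,\lambda)\le\gamma J/(3N)$. There are $\lesssim_K1$ choices for $I_J(\lambda)$, and at most $2^J$ choices for the set of non-exceptional steps. Given $I_{j+1}(\lambda)$, there are at most $2^{(N-q+\gamma/3)K}$ choices for $I_j(\lambda)$ at an exceptional step, and at most $2^{NK}$ otherwise. The number of cubes is thus
\[
\lesssim_K2^J\,2^{(N-q+2\gamma/3)KJ}.
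\]
They have side at most $2^{-KJ}$. By \eqref{gamma}, their union has $\nu$ measure $\lesssim_K2^J2^{-\gamma KJ/3}\le2^{-2c\beta KJ}$. For all other $\lambda$ we have $\gamma^2Y/(60N)\ge2cJ$, by the choice of $c$ in \eqref{constants}. Therefore
\begin{equation}\label{EK}
\int_U2^{-\beta\gamma^2KY(Q^J,\lambda)/(60N)}\,d\nu(\lambda)\lesssim_K2^{-2c\beta KJ}.
\end{equation}

For large $K$ we have $C^J\le2^{cKJ/2}$. Combining \eqref{iterated}, \eqref{telescope} and \eqref{EK} gives
\[
\int_U\|G_{Q^0}(\lambda,\cdot)\|_p^p\,d\nu(\lambda)\lesssim_K\mu(Q)\Big[\mu(3Q)\,2^{-(u+c)KJ+2nb}\Big]^\beta.
\]
Since $|KJ-(M-l)|\le2K$, the lemma now follows from \eqref{rescale}.\qed

\section{Proof of Theorem \ref{main} and Applications}

We use Lemma \ref{mainLemma} in two ways. First we apply it over a bounded range of scales, to improve $H(u)$. Then we apply it over all scales, with $u=m$.

\begin{proposition}\label{bootstrap}
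Let $0\le u\le m$. If $H(u)$ holds, then so does $H(u')$, where $u':=\min\{m,u+c\}$. Consequently, $H(m)$ holds.
\end{proposition}

\begin{proof}
Let $v<u'$, and choose $\varepsilon>0$ such that $v':=u'-2n\varepsilon>v$. Fix a large $K$, and let $R\in\N$. For each cube $U$ and each level $l$, put
\[
F_{U,l}:=\{x:\bb_U(x;l,l+R)\le\varepsilon R\}.
\]
Let $Q\in\calD_l$. Write $\phi_{l+R+K}=\phi_{l+K}+\sum_{l\le M<l+R}\Delta_M$, and note that $(m-u-c)(M-l)\le(m-u')R$ in this sum. Lemma \ref{mainLemma} and \eqref{lowFreq} give
\[
\int_U\|\phi_{l+R+K}*\pi_{\lambda\sharp}(\mu|_{F_{U,l}\cap Q})\|_p^p\,d\nu(\lambda)\lesssim_KR^2\mu(Q)\big[2^{ml}\mu(3Q)2^{(m-v')R}\big]^\beta.
\]

Every finite measure $\sigma$ on $\R^m$ satisfies $\sum_Z\sigma(Z)^p\lesssim2^{-m\beta j}\|\phi_{j+K}*\sigma\|_p^p$, where $Z$ runs over the dyadic cubes of side $2^{-j}$. To see this, convolve with $2^{mj}\psi(2^j\cdot)$, where $\psi\ge0$ is a Schwartz function with spectrum in $B(0,1)$ and $\psi\ge1$ on $[-1,1]^m$. We take $j=l+R$ and write
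\[
X_{Q,Z}:=F_{U,l}\cap Q\cap\pi_\lambda^{-1}(Z),\qquad\lambda\in U.
\]
Then
\begin{equation}\label{cells}
\int_U\sum_Z\mu(X_{Q,Z})^p\,d\nu(\lambda)\lesssim_KR^2\mu(Q)\big[2^{-v'R}\mu(3Q)\big]^\beta.
\end{equation}

Put $D:=2^{(v'-v)R/3}$. Suppose that $\lambda\in U$ and $x\in X_{Q,Z}$, and consider the conditions
\begin{gather*}
\mu(3Q\cap\pi_\lambda^{-1}(3Z))\le D\mu(X_{Q,Z}),\qquad\mu(X_{Q,Z})\le D2^{-v'R}\mu(3Q),\\
\mu(3Q)\le D\mu(B(x,2^{-l-1})).
\end{gather*}
Together they imply $\rho_R(\lambda,x,t)\le D^32^{-v'R}=2^{-vR}$ for all $t\in[l,l+1]$.

The first condition fails on a set of $\nu\times\mu$ measure $\lesssim D^{-1}$, because the sets $3Q\cap\pi_\lambda^{-1}(3Z)$ have bounded overlap. The same bound holds for the third, as one sees by dividing $Q$ into boundedly many cubes of diameter at most $2^{-l-1}$. By \eqref{cells} and Markov's inequality, the second fails on a set of measure $\lesssim_KR^2D^{-\beta}$. These bounds are uniform in $l$, and tend to zero as $R\to\infty$.

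It remains to account for the pairs with $\lambda\in U$ and $x\notin F_{U,l}$. For fixed $(\lambda,x)$, the set of such $l$ has upper density at most $\varepsilon^{-1}$ times the upper density of the bad levels. By Fatou's lemma, used in both directions,
\[
\iint\ld\{t:\rho_R(\lambda,x,t)>2^{-vR}\}\,d\mu\,d\nu\le\frac{\eta_K}\varepsilon+o(1)\qquad\text{as }R\to\infty.
\]
Now Lemma \ref{densities} yields
\[
\limsup_{R\to\infty}\iint\ud\{t:\rho_{R+2}(\lambda,x,t)>2^{1-vR}\}\,d\mu\,d\nu\le\frac{\eta_K}\varepsilon.
\]
The left-hand side does not depend on $K$, so it vanishes by Lemma \ref{fewBad}. As $v<u'$ was arbitrary, $H(u')$ follows. Starting from $H(0)$, we reach $H(m)$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a Borel set $X$, let $h_X^\lambda(z)$ be the upper derivative of $\pi_{\lambda\sharp}(\mu|_X)$ with respect to $\calL^m$ at $z$. This is a Borel function of $(\lambda,z)$. Let $E$ be the Borel set of those $\lambda$ for which either (a) fails, or the relation
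\begin{equation}\label{sliceLimit}
\lim_{l\to\infty}\frac1l\log\frac{h^\lambda_{Q_l(x)}(\pi_\lambda(x))}{2^{ml}\mu(Q_l(x))}=0
\end{equation}
fails on a set of positive $\mu$ measure.

We first check that (b) holds for $\lambda\notin E$. When (a) holds, for every Borel set $X$ we have
\begin{equation}\label{disintegration}
h^\lambda_X(z)=\mu_{\lambda,z}(X)\,h^\lambda_\Omega(z)\quad\text{and}\quad0<h_\Omega^\lambda(z)<\infty
\end{equation}
for $\pi_{\lambda\sharp}\mu$ almost every $z$. So \eqref{sliceLimit} gives (b) for local dimensions computed with dyadic cubes. These agree almost everywhere with the usual ones. Indeed, by the Borel--Cantelli lemma, any finite measure $\sigma$ satisfies
\begin{equation}\label{triple}
\sigma(3Q_l(x))\le l^2\sigma(Q_l(x))\qquad\text{for all large }l,
\end{equation}
for $\sigma$ almost every $x$.

If $\dim E>N-q$, then Frostman's lemma provides $\gamma$ and a measure $\nu$ on $E$ as in \eqref{gamma}. It therefore suffices to show that $\nu(E)=0$ for every such $\nu$. By Proposition \ref{bootstrap}, we may use Lemma \ref{fewBad} with $u=m$.

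Fix $0<\varepsilon<c/(4n)$. For large $K$, a cube $U$ and $j\in\N$, let
\[
F=F_{K,U,j}:=\{x:\bb_U(x;0,M)\le\varepsilon M+j\text{ for all }M\}.
\]
For fixed $K$, the sets $U\times F_{K,U,j}$ cover all pairs $(\lambda,x)$ whose bad levels have upper density less than $\varepsilon$. The remaining pairs have measure at most $\eta_K/\varepsilon$. Letting $K$ vary, we see that the countably many sets $U\times F_{K,U,j}$ cover $\nu\times\mu$ almost every pair.

Let $Q\in\calD_l$, and apply Lemma \ref{mainLemma} to $F\cap Q$ with $b=\varepsilon M+j$. The exponent there is
\[
-c(M-l)+2n(\varepsilon M+j)\le-\tfrac c2(M-l)+2n\varepsilon l+2nj.
\]
So the series $(\phi_{l+K}+\sum_{M\ge l}\Delta_M)*\pi_{\lambda\sharp}(\mu|_{F\cap Q})$ converges absolutely in $L^p(\nu|_U\times\calL^m)$. It follows that $\pi_{\lambda\sharp}(\mu|_{F\cap Q})\ll\calL^m$ for $\nu$ almost every $\lambda\in U$, and that
\begin{equation}\label{LpDensity}
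\int_U\|h^\lambda_{F\cap Q}\|_p^p\,d\nu(\lambda)\lesssim_{K,j}\mu(Q)\big[2^{ml}\mu(3Q)2^{2n\varepsilon l}\big]^\beta.
\end{equation}
By the covering property above, (a) holds for $\nu$ almost every $\lambda$.

Divide \eqref{LpDensity} by $[2^{ml}\mu(3Q)]^\beta$ and sum over $Q\in\calD_l$. This gives
\[
\int_U\int_F\bigg(\frac{h^\lambda_{F\cap Q_l(x)}(\pi_\lambda(x))}{2^{ml}\mu(3Q_l(x))}\bigg)^\beta d\mu(x)\,d\nu(\lambda)\lesssim_{K,j}2^{2n\varepsilon\beta l}.
\]
By the Borel--Cantelli lemma, for almost every $(\lambda,x)\in U\times F$ the fraction is at most $2^{3n\varepsilon l}$ for all large $l$. By \eqref{disintegration} and the density theorem for the measures $\mu_{\lambda,z}$, we also have
\[
\frac{h^\lambda_{F\cap Q_l(x)}(\pi_\lambda(x))}{h^\lambda_{Q_l(x)}(\pi_\lambda(x))}\to1
\]
almost everywhere on $U\times F$. Using \eqref{triple} and letting $\varepsilon\to0$, we find that the upper limit in \eqref{sliceLimit} is at most $0$ for $\nu\times\mu$ almost every $(\lambda,x)$.

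The lower limit is elementary. If (a) holds, the set of $x$ for which the fraction in \eqref{sliceLimit} is smaller than $l^{-2}$ has $\mu$ measure at most
\[
\sum_{Q\in\calD_l}l^{-2}2^{ml}\mu(Q)\,\calL^m(\pi_\lambda(\overline Q\cap\Omega))\lesssim l^{-2}.
\]
One more application of the Borel--Cantelli lemma proves \eqref{sliceLimit}. Thus $\nu(E)=0$.
\end{proof}

\subsection{Applications and the Sharpness of Theorem \ref{main}}\label{sharpness}

We begin with the orthogonal projections $P_V$ onto the planes $V\in G(n,m)$. Up to linear isomorphisms of the target and permutations of the coordinates, these are the maps
\[
\pi_\lambda(x',x'')=x'+\lambda x'',\qquad(x',x'')\in\R^m\times\R^{n-m},
\]
where $\lambda$ is an $m\times(n-m)$ matrix. For a unit vector $(v',v'')$ we have $|\nabla_\lambda(e\cdot(v'+\lambda v''))|=|v''|$, and this gives \eqref{transversality}. Theorems \ref{main} and \ref{examples} yield the following.

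\begin{cor}\label{orthogonal}
Let $\mu$ be an $s$-scaling measure on $\R^n$ with $s>m$, for instance any self-similar or self-conformal measure of dimension $s>m$. Then, for all $V\in G(n,m)$ outside a set of dimension at most
\[
m(n-m)+m-\lceil s\rceil,
\]
the measure $P_{V\sharp}\mu$ is absolutely continuous, and almost all slices of $\mu$ by translates of $V^\perp$ have dimension at least $s-m$. In the plane, the exceptional set has dimension zero.
\end{cor}

The bound is attained for every non-integer $s\in(m,n)$. Let $j:=\lceil s\rceil-1$, and let $\sigma$ be the natural measure on a central Cantor set of dimension $s-j$. The measure
\[
\mu:=\calL^j|_{[0,1]^j}\times\sigma\times\delta_0\qquad\text{on }\R^j\times\R\times\R^{n-j-1}
\]
is $s$-scaling. If $V$ contains a non-zero vector orthogonal to $\R^j$, then $\dim P_V(\R^j)<m$, and hence $\calL^m(P_V(\spt\mu))=0$. Such planes $V$ form a set of dimension
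\[
(n-j-1)+(m-1)(n-m)=m(n-m)+m-\lceil s\rceil.
\]
For integer $s$, our bound coincides with \eqref{falconer}.

In the plane, ``dimension zero'' cannot be improved to ``countable''. Nazarov, Peres and Shmerkin \cite{NPS} found products of Cantor measures, and Rapaport \cite{Ra} a self-similar measure with dense rotations, which have dimension greater than one and singular projections in a dense $G_\delta$ set of directions.

Our second application concerns the maps $T_r(x)=rx\bmod1$, where $r\ge2$ is an integer. It needs the following lemma, proved in Appendix \ref{appendix}.

\begin{lemma}\label{products}
For $1\le i\le n$, let $\mu_i$ be a non-atomic probability measure on $[0,1)$ which is invariant and ergodic under $T_{r_i}$. Then $\mu_1\times\dots\times\mu_n$ is $s$-scaling with $s=\sum_i\dim\mu_i$.
\end{lemma}

\begin{cor}\label{invariant}
Let $r_1,r_2\ge2$ be any integers.
\begin{itemize}
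\item[(i)] Let $\mu_1,\mu_2$ be invariant and ergodic under $T_{r_1},T_{r_2}$, respectively, with $\dim\mu_1+\dim\mu_2>1$. Then the image of $\mu_1\times\mu_2$ under $(x,y)\mapsto x-\lambda y$ is absolutely continuous for all $\lambda\in\R$ outside a set of dimension zero.
\item[(ii)] Let $A_1,A_2$ be closed sets invariant under $T_{r_1},T_{r_2}$, respectively, with $\dim A_1+\dim A_2>1$. Then, for all $\lambda\in\R$ outside a set of dimension zero,
\[
\calL^1(\{z:\dim[A_1\cap(\lambda A_2+z)]\ge\dim A_1+\dim A_2-1\})>0.
\]
In particular, $\calL^1(A_1-\lambda A_2)>0$.
\end{itemize}
\end{cor}

\begin{proof}
In (i), both measures have positive dimension, so they are non-atomic. Apply Lemma \ref{products} and Theorem \ref{main}. For (ii), take ergodic measures of maximal entropy on $A_1$ and $A_2$. They have the same dimensions as the sets, by \cite{Fu1} and the variational principle. For $\lambda\ne0$, the slice of $A_1\times A_2$ by the line $x-\lambda y=z$ is a similar copy of $A_1\cap(\lambda A_2+z)$.
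\end{proof}

When $r_1$ and $r_2$ are multiplicatively independent, the theorem of Shmerkin \cite{Sh} and Wu \cite{Wu1} gives the matching upper bound for every $\lambda\ne0$ and every $z$. Note that an invariant set may be minimal, and need not contain any non-trivial self-similar subset. So (ii) cannot be deduced from \cite{SS} by passing to subsets.

\subsection{Further Consequences and Limitations}\label{further}

It is shown in \cite{Or1} that a planar set $B$ with $\mathcal H^s(B)>0$, $s>3/2$, contains a point around which positively many circles meet $B$ in dimension at least $s-1$. For scaling measures, $s>1$ is enough.

\begin{cor}
Let $n$ be even, and let $\mu$ be an $s$-scaling measure on $\R^n$ with $s>n/2$. Then, for $\mu$ almost every $\lambda$, the image of $\mu$ under $x\mapsto|x-\lambda|$ is absolutely continuous, and
\[
\calL^1(\{r>0:\dim\{x\in\spt\mu:|x-\lambda|=r\}\ge s-1\})>0.
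\]
\end{cor}

\begin{proof}
The maps $\pi_\lambda(x)=|x-\lambda|^2$, $\lambda\in\R^n$, satisfy $|\nabla_\lambda\Phi_\lambda|\asymp1$. So Theorem \ref{main} applies with $N=n$ and $m=1$. The exceptional set has dimension at most $n+1-\lceil s\rceil\le n/2<s$, and is $\mu$-null by Remark \ref{dimension}.
\end{proof}

For the positivity of the Lebesgue measure of pinned distance sets under regularity assumptions on the pins, see also \cite{Li}.

We close with two limitations. First, Lemma \ref{mainLemma} does not use (S1), but the proof of Theorem \ref{main} does, and we make no claim about Ahlfors regular measures whose sceneries fail to converge. Second, we have assumed transversality of order zero. Families in which the contraction ratio is the parameter, such as Bernoulli convolutions, are therefore not covered.

\appendix

\section{Proof of Lemma \ref{products}}\label{appendix}

We use the maximum norm, so that the scenery of the product is the product of the sceneries. By Theorem \ref{examples}, each $\mu_i$ satisfies (S2) with exponent $\dim\mu_i$. Hence the product satisfies (S2) with exponent $s$. For (S1), by the Stone--Weierstrass theorem and separability, it is enough to prove that
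\begin{equation}\label{joint}
\frac1T\int_0^T\prod_{i=1}^n\varphi_i((\mu_i)_{x_i,t})\,dt
\end{equation}
converges almost everywhere, for given continuous functions $\varphi_i$ on the probability measures on $[-1,1]$.

Consider one factor, and drop the index $i$. Let $\omega=(\omega_j)_{j\in\Z}$ be the two-sided stationary sequence of digits for which $x(\omega):=\sum_{j\ge1}\omega_jr^{-j}$ has law $\mu$, and let $\Sigma$ be the shift. For $1\le j\le\infty$, let $\sigma_j(\omega)$ be the conditional law of $x(\omega)$ given the $j$ digits $\omega_0,\omega_{-1},\dots$. Almost surely $x(\omega)\in\spt\sigma_j(\omega)$ for all $j\le\infty$, and $\sigma_j(\omega)\to\sigma_\infty(\omega)$ weakly by the martingale convergence theorem.

Put $\tau:=\log_2r$. Fix $J\in\N$, and define
\[
f_j(\omega,\theta):=\varphi\big(\sigma_j(\omega)_{x(\omega),J\tau+\theta}\big),\qquad0\le\theta<\tau.
\]
The measure $\sigma_\infty(\omega)$ has at most countably many atoms, so $f_j(\omega,\theta)\to f_\infty(\omega,\theta)$ for all but countably many $\theta$. By Maker's ergodic theorem \cite{Mak}, almost surely
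\[
\frac1T\sum_{j\le T}\int_0^\tau|f_j-f_\infty|(\Sigma^j\omega,\theta)\,d\theta\to0.
\]
The blow-up of $\mu$ on the $r$-adic interval of generation $j$ containing $x(\omega)$ is $\sigma_j(\Sigma^j\omega)$. Therefore
\[
\varphi(\mu_{x(\omega),(j+J)\tau+\theta})=f_j(\Sigma^j\omega,\theta),
\]
unless $x(\Sigma^j\omega)$ is within $r^{-J}$ of $\{0,1\}$. As $\mu$ has no atoms, the density of such $j$ tends to zero as $J\to\infty$.

Let $\Psi_t$ be the suspension flow over $\Sigma$ with constant roof $\tau$. We have shown that $t\mapsto\varphi(\mu_{x(\omega),t})$ can almost surely be approximated arbitrarily well, in the seminorm $\limsup_TT^{-1}\int_0^T|\cdot|\,dt$, by functions $t\mapsto f(\Psi_t(\omega,0))$ with $f$ measurable and $|f|\le\|\varphi\|_\infty$. Averaging $f$ over a short time interval and using the ergodic theorem, we may also take $f$ to be Lipschitz along the orbits.

Choose such a function $f^i$ for each factor. Birkhoff's theorem for the product flow shows that the time averages of $\prod_if^i(\Psi^i_t(\omega^i,\theta_i))$ converge for almost all $(\omega^i)$ and almost all $(\theta_i)$. By the Lipschitz property, we may let $\theta_i\to0$, so they converge for $\theta_i=0$ as well. The averages \eqref{joint} are approximated arbitrarily well by these, and hence converge almost everywhere.\qed

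\end{document}
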